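\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\def\calo{{\mathcal O}}
\def\X{{\mathcal X}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\rto{\dashrightarrow}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\pic}{Pic}

\title[The Hasse principle for families of varieties]{On the Hasse principle for one-dimensional families of varieties over finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\sc Abstract.} Let $C$ be a smooth curve over a finitely generated field $k$ of characteristic 0, and let $X$ be an arbitrary projective variety over its function field $K$. Assume that the transcendence degree of $k$ is large compared with the dimension of $X$ and with the number of parameters on which $X$ depends. We prove that if $X$ has points over the completions of $K$ at all closed points of $C$, then it contains a rationally connected subvariety defined over $K$. For curves and non-rational surfaces we obtain a $K$-point. For instance, all K3 surfaces satisfy the Hasse principle once $k$ has transcendence degree at least 24. The main tool is a Lefschetz theorem for rational maps to non-uniruled varieties.}

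\section{Introduction}

Let $k$ be a finitely generated extension of $\Q$, and let $C$ be a smooth geometrically connected $k$-curve with function field $K$. For a closed point $c\in C$ we write $K_c$ for the completion of $K$ at $c$. A $K$-variety is called {\em locally soluble} if it has a point over every $K_c$.

Locally soluble torsors under a commutative algebraic group form its Tate--Shafarevich group relative to $C$. This group was proven to be finite by Sa\"\i di and Tamagawa \cite{st} for isotrivial abelian varieties. Harari and Szamuely \cite{hs} treated all commutative groups defined over $k$, when $k$ is a number field or $C$ has a rational point. Rapinchuk and Roy \cite{rr} deal with groups of multiplicative type over higher-dimensional bases, and Krashen, Lieblich and Shin \cite{kls} prove a local-global principle for Brauer classes when the base field has transcendence degree at least 3.

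Without a group action Galois cohomology is no longer available, but one may still ask what local solubility implies. Throughout, {\em rationally connected} means geometrically integral and geometrically birational to a smooth projective rationally connected variety; a rational point is an example. Uniruledness and rational curves are also meant in the geometric sense.

\begin{question}\label{mainq}
Does every locally soluble projective $K$-variety contain a rationally connected closed subvariety defined over $K$?
\end{question}

Questions of this type were raised over number fields by Graber, Harris, Mazur and Starr \cite{ghms}, \cite{jumps}. The main theorem of \cite{ghms} is an analogue over $\C$: a family of varieties having a section over a very general curve of large degree contains a subfamily with rationally connected general fibre. The proof discards countably many proper subvarieties of a space of curves, because the degree of a section is not bounded. Over a countable field there may be nothing left.

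We answer Question \ref{mainq} for varieties of any kind, provided $k$ is large enough. Say that a projective $K$-variety $X$ {\em depends on $v$ parameters} if there exist
\begin{itemize}
\item a finite Galois extension $L|K$ with group $\Gamma$,
\item a $\Gamma$-stable subfield $F\subset L$ with $\trdeg(F|\Q)\leq v$,
\item a projective $F$-variety $V$ with a semilinear action of $\Gamma$,
\end{itemize}
and a $\Gamma$-equivariant isomorphism $X\times_KL\cong V\times_FL$. This holds, with $L=K$, if $X$ is defined over a subfield of transcendence degree $v$. It holds with $v=0$ for twists of a variety over a number field by a finite group of automorphisms. It also holds for the objects of a $v$-dimensional moduli space (Lemma \ref{moduli}).

Fix a flat projective model $\X\to C$ of $X$ and denote its closed fibres by $X_c$. By properness there are specialization maps $X(K)\to X_c(k(c))$.

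\begin{theo}\label{main}
Let $X$ be a projective $K$-variety depending on $v$ parameters, and assume
$$\trdeg(k|\Q)>2\dim X+v.$$
Then infinitely many closed points $c\in C$ have the following properties.
\begin{enumerate}
\item[(a)] Every $k(c)$-point of $X_c$ lies on the closure in $\X$ of a rationally connected closed $K$-subvariety of $X$.
\item[(b)] If $X$ contains no rationally connected $K$-subvariety of dimension $\geq 2$, the specialization map $X(K)\to X_c(k(c))$ is surjective.
\item[(c)] Specialization induces a bijection between the $K$-points of $X$ lying on no rational curve and the $k(c)$-points of $X_c$ lying on no rational curve.
\end{enumerate}
\end{theo}

\begin{cor}\label{hasse}
In the situation of the theorem, suppose that $X$ is locally soluble.
\begin{enumerate}
\item[(a)] The variety $X$ contains a rationally connected closed $K$-subvariety. In particular, it has a point over $Kk'$ for some finite extension $k'|k$.
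\item[(b)] If $X$ is a curve, or a geometrically integral surface that is not geometrically rational, then $X(K)\neq\emptyset$.
\end{enumerate}
\end{cor}

\begin{cor}\label{k3}
If $\trdeg(k|\Q)\geq 24$, every locally soluble K3 or Enriques surface over $K$ has a $K$-point.
\end{cor}

The proofs are in Section 3. They rest on the following geometric statement, which is established in Section 2.

\begin{theo}\label{lef}
Let $F$ be a field of characteristic 0, let $Y$ be a smooth projective geometrically connected $F$-variety, and let $D\subset Y$ be a smooth ample divisor. Let $W$ be a geometrically integral projective $F$-variety that is not uniruled. If $\dim Y\geq 2\dim W+2$, restriction to $D$ induces a bijection
$$\{\text{dominant rational maps } Y\rto W\}\stackrel\sim\to\{\text{dominant rational maps } D\rto W\}.$$
\end{theo}

The closest earlier result is the theorem of Sommese \cite{som}, according to which a surjective {\em morphism} $D\to W$ extends to $Y$ as soon as $\dim Y\geq\dim W+3$. Litt \cite{litt} has developed it into a general theory. His results cover sections of smooth proper families with nef relative cotangent bundle over a projective base, with no condition on the number of parameters. De Fernex and Lau \cite{dfl} extend rationally connected fibrations from ample subvarieties. If $X$ contains no rational curves, all rational maps we shall meet are morphisms, and Theorem \ref{main} can be deduced from Sommese's theorem. The new case is that of varieties which, like K3 surfaces, may carry infinitely many rational curves. To handle it we extend the fibres of a rational map one at a time, first formally and then by an algebraization argument going back to Hartshorne \cite{har}.

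Our results fall short of a full answer to Question \ref{mainq}. They do not apply when $k$ is a number field, nor when the number of parameters of $X$ is close to the transcendence degree of $k$. Nor do they bear on the finiteness question for non-constant tori posed in \cite{hs}. Section 4 contains some variants, as well as an example showing that no lower bound on the transcendence degree ensures the Hasse principle for all varieties at once.

\section{Rational maps to non-uniruled varieties}

This section is devoted to Theorem \ref{lef}. In the two lemmas below the base field is $\C$. The first one is well known, and it is the only place where non-uniruledness is used.

\begin{lem}\label{almost}
Let $f:T\rto W$ be a dominant rational map of irreducible projective varieties, with $T$ smooth and $W$ not uniruled. There is a smooth dense open subset $W^\circ\subset W$ such that the part of the closed graph of $f$ lying over $W^\circ$ projects isomorphically onto an open subset $U\subset T$, and the resulting morphism $U\to W^\circ$ is smooth and proper.
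\end{lem}

\begin{proof}
Let $G\subset T\times W$ be the closed graph and $I\subset T$ the indeterminacy locus. By Zariski's main theorem, the fibre of $G$ over a point of $I$ is connected of positive dimension. It is also the image of a fibre of a sequence of smooth blowups resolving $f$, so it is rationally chain connected. Hence each of its points lies on a rational curve.

The image of $G\cap(I\times W)$ in $W$ is therefore a closed subset covered by rational curves. It is different from $W$, since $W$ is not uniruled and $\C$ is uncountable. We take its complement and shrink it using generic smoothness.
\end{proof}

In particular, the general fibres of $f$ are smooth and projective, with trivial normal bundle. The next lemma shows that subvarieties of this kind extend off an ample divisor.

\begin{lem}\label{leaf}
Let $D$ be a smooth ample divisor in a smooth connected projective variety $Y$. Let $f:U\to W^\circ$ be a smooth proper morphism from an open subset $U\subset D$ to a smooth variety, and let $\Phi$ be a connected component of a closed fibre of $f$. If $r:=\dim\Phi\geq 2$, there is an integral closed subvariety $\Lambda\subset Y$ of dimension $r+1$ such that $\Lambda\cap D=\Phi$ as sets.
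\end{lem}

\begin{proof}
We first construct $\Lambda$ formally along $\Phi$. Let $x_1,\dots,x_e$ be the pullbacks of local coordinates centred at $f(\Phi)$. Near $\Phi$ they generate the ideal ${\mathcal I}$ of $\Phi$ in $D$. So if ${\mathcal J}$ is the ideal of $\Phi$ in $Y$, we have an exact sequence
\begin{equation}\label{conormal}
0\to\calo_\Phi(-D)\to{\mathcal J}/{\mathcal J}^2\to\calo_\Phi^{\oplus e}\to 0.
\end{equation}
For $a\geq 1$ the kernel of the surjection $\calo_Y/{\mathcal J}^a\to\calo_D/{\mathcal I}^a$ is isomorphic to $(\calo_Y/{\mathcal J}^{a-1})(-D)$. Taking symmetric powers in (\ref{conormal}), we see that this kernel has a finite filtration with quotients of the form $\calo_\Phi(-jD)$, where $j\geq 1$. As $r\geq 2$, these sheaves have neither $H^0$ nor $H^1$, by Kodaira vanishing. Thus
$$H^0(\Phi,\calo_Y/{\mathcal J}^a)\stackrel\sim\to H^0(\Phi,\calo_D/{\mathcal I}^a)$$
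for all $a$, and each $x_i$ lifts to a compatible system of sections $y_i$ of the sheaves $\calo_Y/{\mathcal J}^a$. Set
$${\mathcal A}_a:=(\calo_Y/{\mathcal J}^a)/(y_1,\dots,y_e).$$
Together with a local equation of $D$, the $y_i$ give a local basis of ${\mathcal J}/{\mathcal J}^2$. Hence the filtration of ${\mathcal A}_a$ by the powers of the ideal of $D$ has quotients $\calo_\Phi(-jD)$ for $0\leq j<a$.

Now consider the graded ring $S=\bigoplus_{m\geq 0}S_m$, where
$$S_m:=\varprojlim_a H^0(\Phi,{\mathcal A}_a(mD)).$$
The order of vanishing along $\Phi$ defines a separated filtration on $S_m$, whose $j$-th quotient embeds in $H^0(\Phi,\calo((m-j)D))$. Since $\Phi$ is integral, we see by looking at leading terms that $S$ is a domain. Moreover,
\begin{equation}\label{growth}
\dim S_m\leq\sum_{i=0}^m h^0(\Phi,\calo(iD))=(D^r\cdot\Phi)\frac{m^{r+1}}{(r+1)!}+O(m^r).
\end{equation}

The kernel of the restriction map $\bigoplus_m H^0(Y,\calo(mD))\to S$ is a homogeneous prime ideal. It is contained in the ideal of $\Phi$, and it does not contain the section defining $D$, which vanishes to order exactly 1. So it defines an integral closed subvariety $\Lambda\subset Y$ with $\Phi\subset\Lambda\not\subset D$. In particular, $\dim\Lambda\geq r+1$.

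The Hilbert function of $\Lambda$ is bounded by (\ref{growth}). Therefore $\dim\Lambda=r+1$ and
$$D^{r+1}\cdot\Lambda\leq D^r\cdot\Phi.$$
On the other hand, $D\cdot\Lambda$ is an effective $r$-cycle with support $\Lambda\cap D$, and $\Phi$ is one of its components. As $D$ is ample, the inequality forces $D\cdot\Lambda=\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lef}]
Put $n=\dim Y$ and $e=\dim W$. Since $n\geq 2$, the divisor $D$ is geometrically integral. The case $e=0$ is trivial, so we assume $e\geq 1$.

It suffices to treat the case $F=\C$. Indeed, any finite amount of data is defined over a finitely generated field $F_1$, which we may embed in $\C$. Injectivity over $\C$ implies injectivity over $F_1$. The extension over $\C$ of a map defined over $F_1$ is unique, hence invariant under ${\rm Aut}(\C|F_1)$, hence defined over $F_1$.

We shall use the following observation twice.
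\begin{itemize}
\item[$(*)$] If two closed subsets of $Y$ of pure dimension $n-e$ meet, then they meet at a point of $D$.
\end{itemize}
This holds because $Y$ is smooth, so that their intersection has dimension at least $n-2e>0$, and $D$ is ample.

Let $g:Y\rto W$ be dominant. By Lemma \ref{almost} its general fibres are closed in $Y$, of pure dimension $n-e>0$, and contained in the domain of definition of $g$. They meet $D$, so $g|_D$ is dominant. Thus the map of the theorem is well defined.

Suppose $g$ and $g'$ have the same restriction to $D$, and let $y\in Y$ be a general point. The fibres of $g$ and $g'$ through $y$ meet at a point of $D$ by $(*)$, and both maps are defined there. Hence $g(y)=g'(y)$. This proves injectivity.

For surjectivity, let $f:D\rto W$ be dominant, and choose $f:U\to W^\circ$ as in Lemma \ref{almost}. Its fibres have dimension $n-1-e\geq e+1\geq 2$. By Lemma \ref{leaf}, for each $w\in W^\circ(\C)$ there is an integral closed subvariety $\Lambda\subset Y$ of dimension $n-e$ with $\Lambda\cap D\subset f^{-1}(w)$.

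The pairs $(w,\Lambda)$ with these properties form a countable union of constructible subsets of $W^\circ\times{\rm Hilb}(Y)$. As $\C$ is uncountable, one of these subsets dominates $W^\circ$. Cutting it down, we obtain an irreducible variety $T$, a dominant quasi-finite morphism $\tau:T\to W^\circ$, and a flat family ${\mathcal L}\subset T\times Y$ whose fibres $\Lambda_t$ are integral of dimension $n-e$ and satisfy
$$\Lambda_t\cap D\subset f^{-1}(\tau(t)).$$
The variety ${\mathcal L}$ is irreducible of dimension $n$.

By $(*)$, if $\Lambda_t$ meets $\Lambda_{t'}$, then $\tau(t)=\tau(t')$. It follows that the projection ${\mathcal L}\to Y$ has finite fibres, so it is dominant. It also follows that the image of ${\mathcal L}$ in $Y\times W$ projects injectively to $Y$. Since we are in characteristic 0, the closure of this image is the graph of a dominant rational map $g:Y\rto W$.

Applying Lemma \ref{almost} to $g$, we see that for general $t$ the map $g$ is defined on the whole of $\Lambda_t$, with constant value $\tau(t)$. So $g$ and $f$ agree on the sets $\Lambda_t\cap D$ for general $t$. Each of these contains a component of $f^{-1}(\tau(t))$, so their union is dense in $D$. Thus $g|_D=f$.
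\end{proof}

\section{Specialization of rational points}

We now place ourselves in the situation of Theorem \ref{main}, and choose $L$, $\Gamma$, $F$, $V$ as in the introduction. After replacing $F$ by its algebraic closure in $L$, we may assume that $L|F$ is a regular extension. Its transcendence degree $n$ satisfies
\begin{equation}\label{range}
n\geq\trdeg(k|\Q)+1-v\geq 2\dim X+2.
\end{equation}

Normalize a projective model of $K|F^\Gamma$ in $L$ and resolve singularities equivariantly. This gives a smooth projective geometrically connected $F$-variety $Y$ of dimension $n$, with function field $L$ and a semilinear action of $\Gamma$. The fields $F$ and $k$ may be unrelated, so we first have to find divisors on $Y$ that come from closed points of $C$.

\begin{lem}\label{points}
There are infinitely many closed points $c\in C$ such that:
\begin{enumerate}
\item[(i)] $L|K$ is unramified at $c$, and $L$ has a single place above $c$;
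\item[(ii)] the valuation ring $\calo$ of this place is the local ring of a smooth ample $\Gamma$-stable divisor $D\subset Y$;
\item[(iii)] the isomorphism $X\times_KL\cong V\times_FL$ extends to a $\Gamma$-equivariant isomorphism $\X\times_C\calo\cong V\times_F\calo$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a very ample line bundle on the $F^\Gamma$-variety $Y/\Gamma$, and let $H$ be its space of sections. It defines an ample base point free linear system of $\Gamma$-stable divisors on $Y$. By Bertini's theorem some $s_0\in H$ has a smooth divisor on $Y$.

The quotients $s/s_0$ for $s\in H$ form an additive group that generates $K$ as a field, so this group is contained neither in $k$ nor in $F$. As no group is the union of two proper subgroups, we find $\varphi=s/s_0$ outside $k\cup F$. For all but finitely many $\lambda\in\Q$ the divisor $D_\lambda$ of $s-\lambda s_0$ on $Y$ is smooth, and it is then integral because $n\geq 2$. Since $\varphi\notin F$, these divisors are pairwise distinct, and $\varphi-\lambda$ is a uniformizer in the local ring $\calo_\lambda$ of $D_\lambda$. Note that $F\subset\calo_\lambda$, and that any given element of $L$ lies in $\calo_\lambda$ for almost all $\lambda$.

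We claim that $k\subset\calo_\lambda$ for almost all $\lambda$. As $k$ is algebraically closed in $K$, the element $\varphi$ is transcendental over $k$. So there is a $k$-derivation $\partial$ of $L$ with $\partial\varphi=1$. Choose finitely many generators of the field $F$, and finitely many generators of the $F$-algebra of an affine open subset of $Y$. For almost all $\lambda$ these elements and their derivatives lie in $\calo_\lambda$, and then $\partial\calo_\lambda\subset\calo_\lambda$. Given $a\in k^*$, write $a=u(\varphi-\lambda)^m$ with $u\in\calo_\lambda^*$. We have
$$0=\frac{\partial a}{a}=\frac{\partial u}{u}+\frac{m}{\varphi-\lambda},$$
whence $m=0$. This proves the claim.

For almost all $\lambda$ the ring $\calo_\lambda\cap K$ is therefore the local ring of a closed point $c_\lambda$ of the smooth compactification of $C$. These points are distinct, since $\varphi(c_\lambda)=\lambda$. So almost all of them lie in a fixed affine open subset $C'\subset C$ over which $L|K$ is unramified. As $D_\lambda$ is $\Gamma$-stable, we get (i) and (ii).

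Finally, let $B\subset L$ be the subring generated by $F$ and $k[C']$. Both $\X$ and $V$ give schemes of finite presentation over $B$. The isomorphism between their base changes to $L$ is defined over a finitely generated $B$-subalgebra of $L$, and this subalgebra is contained in $\calo_\lambda$ for almost all $\lambda$. Equivariance can be checked on generic fibres, by flatness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that every $c$ as in Lemma \ref{points} has the required properties. The ring $\calo$ is a finite \'etale Galois extension of $\calo_{C,c}$ with group $\Gamma$, and its residue field is $F(D)$. By (iii), the specialization map $X(K)\to X_c(k(c))$ is obtained by taking $\Gamma$-invariants in
\begin{equation}\label{spec}
V(L)=V(\calo)\to V(F(D)).
\end{equation}

\smallskip\noindent{\em Proof of (a).} Let $x\in V(F(D))$ be $\Gamma$-invariant, and let $Z\subset V$ be the closure of its image. Then $Z$ is geometrically integral and $\Gamma$-stable, and $x$ identifies $F(Z)$ with a $\Gamma$-stable subfield of $F(D)$.

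Consider the maximal rationally connected fibration $Z\rto W$ of Campana and Koll\'ar--Miyaoka--Mori, formed on a smooth model of $Z$ (see \cite{kol}, IV.5). Its base is not uniruled by (\cite{ghs}, Corollary 1.4). Thus $E:=F(W)$ is the unique intermediate field of $F(Z)|F$ such that $E|F$ is the function field of a non-uniruled variety and $F(Z)|E$ is that of a rationally connected variety. By uniqueness, $E$ is $\Gamma$-stable.

By (\ref{range}) we may apply Theorem \ref{lef} to the dominant map $D\rto W$. It extends uniquely to a dominant map $g:Y\rto W$. In other words, the inclusion $E\subset F(D)$ lifts to a unique $F$-embedding
$$\iota:E\to\calo.$$
For $\gamma\in\Gamma$ the map $\gamma\iota\gamma^{-1}$ is another such lift, so $\iota$ is $\Gamma$-equivariant.

Let $R_E\subset V\times_FE$ be the generic fibre over $W$ of the closed graph of $Z\rto W$. It is a $\Gamma$-stable rationally connected $E$-variety with function field $F(Z)$. Its base change along $\iota$ is a $\Gamma$-stable closed subscheme of $V\times_F\calo$ that is flat over $\calo$, and whose special fibre contains $x$. By Galois descent this subscheme comes from a flat closed subscheme of $\X\times_C\calo_{C,c}$. The generic fibre $R\subset X$ of the latter is rationally connected, and by flatness $x$ lies on the closure of $R$.

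\smallskip\noindent{\em Proof of (b).} We keep the above notation. By assumption $\dim R\leq 1$. If $\dim R=0$, then $R$ is a $K$-point specializing to $x$. So assume $\dim R=1$.

The normalization $Q$ of $R_E$ is a smooth conic over $E$ on which $\Gamma$ acts, and $x$ lifts to an invariant point $q\in Q(F(D))$. The scheme $Q\times_E\calo$ descends to a smooth conic ${\mathcal Q}$ over $\calo_{C,c}$, equipped with a morphism to $\X$. The point $q$ descends to a $k(c)$-point of ${\mathcal Q}$ above $x$. It is enough to prove that the generic fibre ${\mathcal Q}_K$ carries a line bundle of degree 1. Indeed, ${\mathcal Q}$ is then a projective line over $\calo_{C,c}$, so $q$ lifts to a section.

Let $\Lambda$ be the generic fibre of $g$. By Lemma \ref{almost}, applied after embedding $F$ in $\C$, it is a smooth projective integral $E$-scheme. It has function field $L$, and $\Gamma$ acts on it. The generic fibre $\Phi$ of $D\rto W$ is a smooth ample $\Gamma$-stable divisor in $\Lambda$, with function field $F(D)$. As $\dim W\leq\dim X-1$, we get from (\ref{range})
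$$\dim\Lambda=n-\dim W\geq\dim X+3\geq 4.$$

Over an algebraic closure $\overline E$, each connected component $\Lambda'$ of $\Lambda$ contains exactly one connected component $\Phi'$ of $\Phi$. The Grothendieck--Lefschetz theorem (\cite{laz}, Example 3.1.25) gives $\pic\Lambda'\stackrel\sim\to\pic\Phi'$, and hence also
$$\pic({\bf P}^1\times\Lambda')\stackrel\sim\to\pic({\bf P}^1\times\Phi').$$
The invertible functions on both sides are the nonzero constants. So restriction from $Q\times_E\Lambda$ to $Q\times_E\Phi$ is an equivalence between the groupoids of line bundles over $\overline E$. By Galois descent it is an equivalence over $E$ as well. Being compatible with the action of $\Gamma$, it induces an equivalence on $\Gamma$-linearized line bundles.

Now the closure of $q$ in $Q\times_E\Phi$ is a $\Gamma$-stable divisor. It defines a $\Gamma$-linearized line bundle of degree 1 on the fibres over $\Phi$. Extend this bundle to $Q\times_E\Lambda$ and restrict it to $Q\times_EL$. The result has degree 1, and its linearization allows us to descend it to ${\mathcal Q}_K$, as required.

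\smallskip\noindent{\em Proof of (c).} Whether a field-valued point of $V$ lies on a rational curve depends only on its image $z$ in the scheme $V$. Suppose that $z$ lies on no rational curve and is the image of an $L$-point or of an $F(D)$-point. The closure of $z$ is then geometrically integral. It is not uniruled, for otherwise a rational curve would pass through each of its geometric points. By Theorem \ref{lef}, the map (\ref{spec}) induces a bijection between the $L$-points with image $z$ and the $F(D)$-points with image $z$. It remains to take the union over all such $z$ and to pass to $\Gamma$-invariants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hasse}]
Choose $c$ as in the theorem. A $K_c$-point of $X$ specializes to a $k(c)$-point of $X_c$, so part (a) of the theorem yields a rationally connected subvariety $R\subset X$. By the theorem of Graber, Harris and Starr \cite{ghs}, a resolution of $R$ has a point over $K\bar k$. This proves (a). Since a rationally connected surface is geometrically rational, (b) follows from part (b) of the theorem.
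\end{proof}

To obtain Corollary \ref{k3} we need to count parameters.

\begin{lem}\label{moduli}
Let ${\mathcal M}$ be a separated Deligne--Mumford stack of finite type over $\Q$ and of dimension $v$, carrying a family of projective varieties. The fibre $X$ of this family over an object $\xi\in{\mathcal M}(K)$ depends on $v$ parameters.
\end{lem}

\begin{proof}
Let $K_1\subset K$ be the residue field of the image of $\xi$ in the coarse moduli space. It has transcendence degree at most $v$. Over $\overline K$ the object $\xi$ becomes isomorphic to an object $\eta$ defined over the algebraic closure $\overline{K}_1\subset\overline K$ of $K_1$. Choose a finite Galois extension $L|K$ so large that $\eta$ is defined over $F:=L\cap\overline{K}_1$ and the isomorphism is defined over $L$. The field $F$ is stable under $\Gamma={\rm Gal}(L|K)$ and algebraically closed in $L$.

The descent datum of $\xi$ consists of $L$-points of the finite $F$-schemes ${\rm Isom}(\gamma^*\eta,\eta)$ for $\gamma\in\Gamma$. These points are defined over $F$. They give the required action of $\Gamma$ on the fibre $V$ over $\eta$.
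\end{proof}

\begin{proof}[Proof of Corollary \ref{k3}]
Polarized K3 surfaces of a given degree form a separated Deligne--Mumford stack of finite type over $\Q$, of dimension 19 (\cite{huy}, Chapter 5). The corresponding stacks for Enriques surfaces have dimension 10. By Lemma \ref{moduli} we may take $v=19$ in both cases. Then $2\dim X+v=23$, and Corollary \ref{hasse} (b) applies.
\end{proof}

\section{Remarks and Complements}

We first note that the bound in Theorem \ref{main} is uniform in families.

\begin{cor}
Fix an integer $N$ and a polynomial $P$. There is an integer $d(N,P)$ such that, whenever $\trdeg(k|\Q)\geq d(N,P)$, Question \ref{mainq} has a positive answer for every curve $C$ over $k$ and every closed subvariety of ${\bf P}^N_K$ with Hilbert polynomial $P$.
\end{cor}

\begin{proof}
Such a subvariety is defined over the residue field of a point of the Hilbert scheme ${\rm Hilb}^P({\bf P}^N_\Q)$. So we may take for $v$ the dimension of this scheme.
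\end{proof}

Next we restate our result in the language of \cite{ghms}, where a {\em pseudosection} of a morphism is a subvariety that dominates the base with rationally connected general fibre. Here only countably many subvarieties of the base have to be tested.

\begin{cor}
Let $\pi:{\mathcal V}\to S$ be a surjective projective morphism of varieties over a number field, with $S$ integral. Assume that the generic fibre $X$ depends on $v$ parameters and that $\dim S\geq 2\dim X+v+2$. If $\pi$ has a rational section over every prime divisor of $S$, then it has a pseudosection.
\end{cor}

\begin{proof}
After shrinking $S$, choose a dominant morphism $S\to S'$ whose generic fibre $C$ is a smooth geometrically connected curve. The closed points of $C$ are generic points of prime divisors of $S$. Now apply Theorem \ref{main} (a), taking for $k$ the function field of $S'$.
\end{proof}

\begin{rema}
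The proof of Theorem \ref{main} with trivial $\Gamma$ also applies to constant varieties over higher-dimensional bases, which is the setting of \cite{rr}. Let $F$ be any field of characteristic 0, let $Y$ be a smooth projective geometrically connected $F$-variety, and let $D\subset Y$ be any smooth ample divisor. Then the analogues of (a), (b) and (c) hold for the map $V(F(Y))\to V(F(D))$, for all projective $F$-varieties $V$ with $2\dim V+2\leq\dim Y$. Thus a single place serves for all these varieties at the same time.
\end{rema}

\begin{rema}
Both hypotheses of Theorem \ref{lef} are needed in some form. For $W={\bf P}^1$ the restriction map is not injective. If $D\subset{\bf P}^n$ is a smooth hypersurface of degree $>n$, the identity map of $W=D$ does not extend, so the bound on $\dim Y$ cannot be lowered beyond $\dim W+2$. We do not know the optimal bound.
\end{rema}

The following standard example shows that the Hasse principle fails for some varieties however large the transcendence degree of $k$ may be.

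\begin{ex}\label{quadric}
Suppose $k$ contains $\sqrt{-1}$ and has transcendence degree $d$. Take $C={\bf P}^1_k\setminus\{0,\infty\}$, with coordinate $t$. A smooth closed point on a model of $k$ gives an embedding $k\subset k_0((t_1))\cdots((t_d))$, where $k_0$ is a number field and $t_i\in k$. Choose $a,b\in\Q^*$ such that the quaternion algebra $(a,b)$ does not split over $k_0$.

By Springer's theorem the Pfister form $\langle\!\langle a,b,t_1,\dots,t_d,t\rangle\!\rangle$ is anisotropic over $K=k(t)$. On the other hand, each field $k(c)$ has cohomological dimension $d+2$, so all $(d+3)$-fold Pfister forms over it are isotropic, by the Milnor conjecture \cite{ovv}. By Hensel's lemma the associated quadric is locally soluble.
\end{ex}

The dimension of this quadric is exponential in $d$, so it lies far outside the range of Theorem \ref{main}. This leaves us with the following question.

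\begin{question}
Under the assumptions of Theorem \ref{main}, does a locally soluble variety always have a $K$-point?
\end{question}

By Corollary \ref{hasse} the first open case is that of geometrically rational surfaces, such as cubic surfaces. Our method does not reach them: the fibres of a rational map to such a surface may all pass through the indeterminacy locus, and then Lemma \ref{leaf} no longer applies.

\end{document}
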